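\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
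\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\len}{\operatorname{len}}

\begin{document}
\title[Deformations and linkage of Gorenstein ideals]{Infinitesimal deformations detect the linkage class of a complete intersection in Gorenstein codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in characteristic zero, a Gorenstein ideal of codimension four which is generically a complete intersection is in the linkage class of a complete intersection (licci) if and only if its conormal module is Cohen--Macaulay. A finite Gorenstein subscheme $Z$ of length $n$ in a smooth fourfold is licci if and only if $\dim\Ext^1(\O_Z,\O_Z)=4n$, and if and only if it is smoothable and unobstructed.
\par
The proof uses the differential graded Lie algebra of skew endomorphisms of a self-dual resolution. Its duality forces a large torus to act on the versal deformation. In a grading supplied by this torus, double links act on degrees as quadratic Cremona transformations, and Noether's inequality gives a descent.
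\end{abstract}

\maketitle

\section*{Introduction}

Fiorenza, Iacono and Martinengo \cite{FIM} showed that the differential graded Lie algebra (DGLA) of endomorphisms of a locally free resolution governs the deformations of a coherent sheaf. One would like to use such a description to decide which sheaves are unobstructed. This is already hard for the structure sheaf of a finite subscheme $Z$ of a smooth variety, where it amounts to finding the smooth points of the Hilbert scheme.

\bigskip

There are two classical cases, namely codimension two and Gorenstein codimension three. In both, a structure theorem for the resolution shows that obstructions vanish. In both, moreover, every ideal is \emph{licci}, that is, connected to a complete intersection by a chain of links \cite{PS,BE}. The second property implies the first in any codimension: by work of Buchweitz and Herzog \cite{Bu,He}, licci ideals are unobstructed, and a licci Gorenstein ideal $I$ has Cohen--Macaulay conormal module $I/I^2$. By a theorem of Huneke \cite{Hu}, the Koszul homology of a licci ideal is Cohen--Macaulay too.

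\bigskip

For Gorenstein ideals, codimension four is the first case in which non-licci ideals occur, and so the first in which one can ask for a converse. Vasconcelos \cite{Va} proved there that, for a generic complete intersection, $I/I^2$ is Cohen--Macaulay exactly when the first Koszul homology is. Ideals with six generators are known to be licci \cite{HM,VV,CGNW}. The spinor structure of the resolution is described in \cite{Re,CLW}. For finite subschemes of threefolds, Jelisiejew, Ramkumar and Sammartano \cite{JRS} conjectured that smoothable and unobstructed implies licci, and proved this for monomial ideals. To our knowledge, no converse was known in Gorenstein codimension four for an arbitrary number of generators. We prove it (Theorems \ref{th.main} and \ref{th.conormal}).

\begin{theorem*}
Over an algebraically closed field of characteristic zero, let $Z$ be a finite Gorenstein subscheme of length $n$ of a smooth fourfold. Then $\dim\Ext^1(\O_Z,\O_Z)\ge 4n$, and the following are equivalent: equality holds; $Z$ is smoothable and unobstructed; $Z$ is licci at each of its points.
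\end{theorem*}

\begin{theorem*}
Let $I$ be a Gorenstein ideal of height four in a regular local ring containing $\Q$, and assume that $I$ is generically a complete intersection. Then $I$ is licci if and only if $I/I^2$ is Cohen--Macaulay.
\end{theorem*}

The inequality is an Euler characteristic computation. The substance of both statements is that a homological condition produces a chain of links. The characterization of unobstructed smoothable points fails in codimension five (Remark \ref{rm.sharp}).

\bigskip

The proof is suggested by derived geometry. Perfect complexes form a $2$-shifted symplectic stack \cite{PTVV}, and the ideals in question behave like a Lagrangian in its self-dual version. Their symmetry groups should therefore be large. We do not use this language in the proofs, and work instead with the DGLA $\s$ of skew endomorphisms of the minimal resolution $F$. Under our hypotheses $\s$ has just two cohomology modules, which are dual to each other. We deduce that the symmetries of the versal deformation act on the fibre of $F$ through a Lagrangian subalgebra. They then contain a torus large enough to provide a grading in which $F$ has the form
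\[
0\to P(-2m)\to\bigoplus_i P(-m-\lambda_i)\to P(-m)^{2r-2}\to\bigoplus_i P(-m+\lambda_i)\to P,
\]
with $\sum\lambda_i^2=m^2$. At a suitable point of the non-licci locus, we show that the grading is nonnegative and that $\sum\lambda_i<3m$. These conditions are familiar from pencils of rational plane curves of degree $m$ with base multiplicities $\lambda_i$. A double link acts on $(m;\lambda)$ as a quadratic transformation, and we lower $m$ as Noether did for plane curves.

Gradings with all first syzygies in one degree, and a quadratic equation for their shifts, were found by Guerrieri, Ni and Weyman \cite{GNW} for ideals of codimension three which are already known to be licci; they also study the combinatorics in higher codimension. Here the grading has to be built from deformation theory alone. Our double links are the tight double links of Kustin and Miller \cite{KM}, and generic links are due to Huneke and Ulrich \cite{HU}.

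\bigskip

Section \ref{sec.dgla} introduces $\s$, and Section \ref{sec.links} collects what we need about links. The torus is constructed in Section \ref{sec.torus}. Section \ref{sec.graded} deals with homogeneous double links. Section \ref{sec.spinors} produces tangent vectors of negative degree, which are used for the descent in Section \ref{sec.descent}. The main theorem is proved in Section \ref{sec.main}, and Section \ref{sec.concl} treats ideals of arbitrary dimension.

\bigskip

All rings are Noetherian and contain $\Q$, and $\K$ is an algebraically closed field of characteristic zero. A \emph{Gorenstein ideal} always means an ideal of height four in a regular local ring, with Gorenstein quotient. We write $\len$ for length and $k(\q)$ for the residue field at a prime $\q$.

\section{Gorenstein ideals and DGLAs of skew endomorphisms}\label{sec.dgla}

Let $I\subset S$ be a Gorenstein ideal with $r$ minimal generators, and put $B=S/I$. The minimal free resolution
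\[
0\to F_4\xrightarrow{d_4}F_3\xrightarrow{d_3}F_2\xrightarrow{d_2}F_1\xrightarrow{d_1}F_0=S
\]
of $B$ has ranks $1,r,2r-2,r,1$. Choose a unital graded-commutative chain map $F\otimes F\to F$ lifting the product of $B$, and project to $F_4\cong S$. By \cite{BE}, this is a perfect graded-symmetric pairing $\langle\ ,\ \rangle$ on $F$. In particular
\begin{equation}\label{eq.adjoint}
\langle d_3x,v\rangle=\langle x,d_2v\rangle,\qquad \langle d_4(1),e\rangle=-d_1(e)
\end{equation}
for $x\in F_3$, $v\in F_2$ and $e\in F_1$.

The skew-adjoint endomorphisms form a sub-DGLA $\s\subset\End^*(F)$, with differential $[d,-]$. The self-adjoint ones form a complementary subcomplex $\s'$. The two are orthogonal for the supertrace pairing, so each is isomorphic to its own dual. Write $F\otimes F=\Sym^2F\oplus\Lambda^2F$ for the eigenspaces of the graded transposition. The pairing identifies
\[
\s^j=(\Lambda^2F)_{4-j},\qquad \s'^j=(\Sym^2F)_{4-j}.
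\]
We set
\[
N(I)=\Hom_S(I,S/I)=\Ext^1_S(B,B),\qquad \delta(I)=\ker(\Sym^2I\to I^2).
\]

\begin{lemma}\label{lem.cohomology}
We have $H^1(\s)=N(I)$, $H^2(\s)\cong\delta(I)$ and $H^3(\s)\cong I/I^2$, and the other cohomology modules vanish. If $\dim S=4$, then
\begin{equation}\label{eq.length}
\len N(I)=\len I/I^2=4\len B+\tfrac12\len\delta(I).
\end{equation}
\end{lemma}

\begin{proof}
Write $F/F_0=G[1]$, so that $G$ resolves $I$. The complex $\Lambda^2F$ has the subcomplex $F_0\wedge F\cong G[1]$, with quotient $(\Sym^2G)[2]$. Hence $H_0(\Lambda^2F)=0$ and there is an exact sequence
\[
0\to H_2(\Lambda^2F)\to\Sym^2I\to I\to H_1(\Lambda^2F)\to0,
\]
whose middle map is a nonzero rational multiple of the product. This computes $H^j(\s)$ for $j\ge2$. Since $\Tor_1(B,B)\cong I/I^2$, it also gives $H^3(\s')=0$.

If $\dim S=4$, self-duality makes $H^j$ and $H^{4-j}$ Matlis dual, both for $\s$ and for $\s'$. So $H^0(\s)=H^1(\s')=0$. The same vanishing follows in general by localizing at the minimal primes of $I$, because $\Ext^0(B,B)$ and $N(I)$ have no other associated primes.

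Finally, let $\dim S=4$. Then $\chi(F\otimes F)=0$, while $\chi(\Sym^2F)-\chi(\Lambda^2F)=2^4\len B$ by the formula for the second Adams operation \cite{GS,Wa}. Thus $\chi(\Lambda^2F)=-8\len B$, which is \eqref{eq.length}.
\end{proof}

\begin{definition}
A \emph{versal pair} $(P,I)$ consists of a formal power series ring $P$ over $\K$ and a Gorenstein ideal $I\subset P$ such that:
\begin{enumerate}
\item $\delta(I)=0$, and $N(I)$ and $I/I^2$ are Cohen--Macaulay of codimension four;
\item the restriction map $\Der_\K(P)\to N(I)$ is surjective.
\end{enumerate}
It is \emph{minimal} if every derivation preserving $I$ lies in $\m\Der_\K(P)$, where $\m$ is the maximal ideal.
\end{definition}

\begin{remark}\label{rm.minimal}
Suppose that a derivation preserves $I$ but not $\m$. By Zariski's lemma, it is a unit multiple of $\partial/\partial t$ for some decomposition $P=P'[[t]]$, and then $I$ is extended from $P'$. So every versal pair is obtained from a minimal one by adjoining variables. For a minimal pair, $N(I)\otimes\K\cong(\m/\m^2)^*$.
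\end{remark}

Let $H\subset\Hilb^n(\A^4)$ be the locus of Gorenstein subschemes at which the tangent space has dimension $4n$. By \eqref{eq.length} and semicontinuity, it is open. Let $\mathcal Z\subset H\times\A^4$ be the universal subscheme.

\begin{proposition}\label{prop.family}
The scheme $H$ is smooth. At each closed point of $\mathcal Z$, the completed local ring of $H\times\A^4$ and the ideal of $\mathcal Z$ form a versal pair.
\end{proposition}

\begin{proof}
Let $[Z]\in H$ and work at one point of $Z$. By Lemma \ref{lem.cohomology}, $H^2(\s)=0$ and every first order deformation is given by a cocycle $x_1\in\s^1$. So $x_1$ extends to a Maurer--Cartan element $x=\sum_{i\geq1} x_it^i$ of $\s$. As in \cite[Section 1]{FIM}, the complex $(F[[t]],d+x)$ resolves a flat deformation. Every tangent vector to $H$ is thus tangent to a formal arc. The tangent cone is then the whole tangent space, and $H$ is smooth.

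Now let $\s$ be the DGLA of the completed ideal of $\mathcal Z$, and let $t_1,\dots,t_{4n}$ be local coordinates on $H$. By flatness, $\s/(t_1,\dots,t_{4n})\s$ is the DGLA of the fibre. Its cohomology has finite length and lies in odd degrees. Suppose that $C$ is a bounded complex of finite free modules, $t$ is a regular element of the maximal ideal, and $H^{\rm even}(C/tC)=0$. Then Nakayama's lemma and the long exact sequence show that $H^{\rm even}(C)=0$, that $t$ is regular on $H^{\rm odd}(C)$, and that $H^{\rm odd}(C)/t=H^{\rm odd}(C/tC)$. Applying this to each $t_i$ in turn gives (1). It also shows that the normal module reduces to that of the fibre. The latter is spanned by the images of the $\partial/\partial t_i$, and (2) follows from Nakayama's lemma.
\end{proof}

\section{Links and their infinitesimal deformations}\label{sec.links}

Call an ideal $I$ of a regular ring $S$ \emph{perfect} if it has height at least four and $S/I$ has a free resolution $F$ of length four with $F_0=S$. The unit ideal is allowed. Let $c=(c_1,\dots,c_4)$ be a regular sequence in $I$, with Koszul complex $K$. The \emph{link} of $I$ by $c$ is $J=(c):I$.

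We recall the following from \cite{PS}. The ideal $J$ is perfect, $(c):J=I$, and $J/(c)\cong\Ext^4_S(S/I,S)$. The dual of the cone of a comparison map $K\to F$ resolves $S/J$, and has terms
\begin{equation}\label{eq.cone}
K_i\oplus F_{5-i}^*.
\end{equation}
If $K_j\to F_j$ is split injective, then $K_{4-j}$ cancels against a summand of $F_j^*$. This construction commutes with any homomorphism to a regular ring in which $c$ remains a regular sequence.

For $S$ local, let $\ell(I)\in\mathbb N\cup\{\infty\}$ be the least number of links leading from $I$ to the unit ideal. A proper ideal is licci exactly when $\ell(I)<\infty$. The next lemma is a form of the theory of generic links \cite{HU}.

\begin{lemma}\label{lem.generic}
Let $I=(f_1,\dots,f_r)\subset S$ be perfect.
\begin{enumerate}
\item There are ideals $\Lambda_n(I)\subset S$ such that, for every homomorphism to a regular local ring $S'$ with $IS'$ of height at least four, $\ell(IS')\le n$ if and only if $\Lambda_n(I)S'=S'$. In particular, the non-licci locus is closed, and $\ell$ is unchanged by local homomorphisms preserving the height of $I$.
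\item Let $S\to S'$ be a flat local homomorphism of regular local rings, and assume $0<\ell(I)<\infty$. Let $x_{ij}\in S'$, for $i\le4<j\le r$, have residues algebraically independent over the residue field of $S$. If the elements $c_i=f_i+\sum_{j>4}x_{ij}f_j$ form a regular sequence, then $\ell((c):IS')<\ell(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be a $4\times r$ matrix of variables, and let $J\subset S[X]$ be the link of $IS[X]$ by the regular sequence $Xf$. Put $\Lambda_0(I)=I$. Let $\Lambda_{n+1}(I)$ be generated by $I$ and by the coefficients of the elements of $\Lambda_n(J)$.

We prove (1) by induction on $n$, and may assume $IS'$ proper. Every link of $IS'$ is the specialization of $J$ at a matrix $x$ over $S'$. So $\ell(IS')\le n+1$ implies $\Lambda_{n+1}(I)S'=S'$. Conversely, suppose that some element of $\Lambda_n(J)$ is a nonzero polynomial over the residue field of $S'$. Choosing rows one at a time, by prime avoidance, we find a rational matrix $x$ at which it does not vanish and for which $xf$ is a regular sequence. The corresponding link has $\ell\le n$.

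For (2), let $\ell(I)=n+1$. In the closed fibre of $\operatorname{Spec}S[X]\to\operatorname{Spec}S$, the primes $\q$ with $\ell(J_\q)\le n$ form a nonempty open set. It is stable under $GL_4(\Q)$, which preserves $J$, and hence under $GL_4$. So it meets the affine space of matrices whose first four columns are the identity, and contains its generic point. Now apply (1) to $J$.
\end{proof}

Let $S$ be a regular local $\K$-algebra. A first order deformation of the pair $(I,(c))$ is a pair $(\varphi,\gamma)$, with $\varphi\in N(I)$ and $\gamma\in N((c))$, such that $\varphi(c_i)\equiv\gamma(c_i)$ modulo $I$. The following is well known; compare \cite{Bu}.

\begin{lemma}\label{lem.deflink}
There is a linear bijection between the first order deformations $(\varphi,\gamma)$ of $(I,(c))$ and the first order deformations $(\psi,\gamma)$ of $(J,(c))$, characterized by
\begin{equation}\label{eq.leibniz}
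\varphi(x)y+x\psi(y)=\gamma(xy)\quad\text{in }S/(c),\qquad x\in I,\ y\in J.
\end{equation}
A derivation which induces $\varphi$ and $\gamma$ also induces $\psi$.
\end{lemma}

\begin{proof}
Given $(\varphi,\gamma)$, lift $K\to F$ to the deformed resolutions over $S[\epsilon]$. The dual cone defines a flat deformation $J_\epsilon\supset(c)_\epsilon$ with $I_\epsilon J_\epsilon\subset(c)_\epsilon$, and this inclusion is \eqref{eq.leibniz}. The equation determines $\psi$ because $(c):I=J$, and it is symmetric in $I$ and $J$. The last assertion is the Leibniz rule.
\end{proof}

\begin{corollary}\label{cor.easy}
If $I\subset S=\K[[x_1,\dots,x_4]]$ is licci of colength $n$, then $\len N(I)=4n$ and $S/I$ is smoothable.
\end{corollary}

\begin{proof}
Use induction on $\ell(I)$, with $J$ a link such that $\ell(J)<\ell(I)$. The pairs $(\varphi,\gamma)$ form a space of dimension $\len N(I)+4\len S/J$. So $\len N(I)-4\len S/I$ is invariant under links, and hence is zero.

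Next, suppose that $J$ has a flat deformation $J_t$ over $\K[[t]]$ whose generic fibre is a local complete intersection. Lift $c$ to a sequence $c_t$ in $J_t$. After adding $t$ times general combinations of generators, $c_t$ generates $J_t$ at the finitely many points of that fibre. Then $(c_t):J_t$ is a deformation of $I$ of the same kind. Finite local complete intersections are smoothable, so $S/I$ is.
\end{proof}

\section{The symmetries of a versal pair}\label{sec.torus}

In this section $(P,I)$ is a minimal versal pair. Choose bases of $F$ in which the pairing has constant matrix. This is possible because matrices congruent to $1$ modulo $\m$ have square roots, given by the binomial series. Thus $F=V\otimes P$. The complex $\s(V)=\s\otimes\K$ has zero differential, and
\[
\s^0(V)=\mathfrak{gl}(V_0)\oplus\mathfrak{gl}(V_1)\oplus\mathfrak{so}(V_2)
\]
is reductive of rank $2r$. A derivation $\xi$ acts entrywise on the matrix of $d$, and gives a cocycle $\xi(d)\in\s^1$. Up to sign, its class is the image of $\xi$ in $N(I)$. The infinitesimal symmetries of $(P,F)$ form the Lie algebra
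\[
\fd=\{(\xi,\phi)\in\Der_\K(P)\oplus\s^0\mid \xi(d)=[d,\phi]\}.
\]
Every such $\xi$ preserves $I$, and so lies in $\m\Der_\K(P)$.

Let $L=\tau_{\le1}\s\simeq N(I)[-1]$, and put $W^j=H^j(L\otimes^{\mathbf L}\K)$. Let $\fa^j$ be the image of the natural map $\iota\colon W^j\to\s^j(V)$.

\begin{lemma}\label{lem.lagrangian}
There is a natural exact sequence
\begin{equation}\label{eq.les}
\cdots\to W^j\xrightarrow{\iota}\s^j(V)\xrightarrow{\iota^*}(W^{-j})^*\to W^{j+1}\to\cdots,
\end{equation}
so that $\fa^j=(\fa^{-j})^\perp$ for the supertrace pairing. Moreover, $\fa^0$ is the image of the map $\fd\to\s^0(V)$ given by $(\xi,\phi)\mapsto\phi\bmod\m$.
\end{lemma}

\begin{proof}
Put $D=\mathbf R\!\Hom_P(-,P)$. The complexes $L$ and $\s/L$ are Cohen--Macaulay modules of codimension four, placed in degrees $1$ and $3$. So $D(\s/L)$ and $DL$ are modules placed in degrees $1$ and $3$. The triangle $D(\s/L)\to D\s\to DL$ is therefore the truncation triangle of $D\s\cong\s$. In other words, the transpose of $L\to\s$ induces an isomorphism $\s/L\simeq DL$. Tensoring with $\K$ gives \eqref{eq.les}.

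The module $\fd$ is the fibre product of $\s^0$ and $\Der_\K(P)$ over the cocycles in $\s^1$. Since $\Der_\K(P)$ surjects onto $H^1(\s)$, the complex
\[
\s^{-3}\to\s^{-2}\to\s^{-1}\to\fd\to\Der_\K(P)
\]
maps quasi-isomorphically to $L$. Take a free resolution $G$ of it which ends with $G^1=\Der_\K(P)$ and has $G^0\to\fd$ surjective. The map $G^0\to G^1$ vanishes modulo $\m$. So $W^0$ is a quotient of $G^0\otimes\K$, and its image in $\s^0(V)$ is that of $\fd$.
\end{proof}

Thus $\fa^0$ is a Lagrangian subalgebra of a reductive Lie algebra. Such subalgebras are classified \cite{De}, but a dimension count is all we need.

\begin{proposition}\label{prop.torus}
There is a torus $\T$ acting on $P$, diagonally in suitable coordinates, and acting semilinearly on $F$, which preserves $d$ and the pairing and has the following two cocharacters:
\begin{enumerate}
\item an integral cocharacter $\eta$ with weight $-m<0$ on $V_0$, weight $0$ on $V_2$, and weights $-\lambda_1,\dots,-\lambda_r$ on $V_1$, where $\sum\lambda_i^2=m^2$;
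\item a rational cocharacter $u$ with weight $-1$ on $V_1$. Its weight on $V_0$ is $-\rho$, where $m\rho=\sum\lambda_i$, and the squares of its weights on $V_2$ add up to $2(r-\rho^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G_n$ be the linear algebraic group of automorphisms of $(P/\m^n,F/\m^nF)$ preserving the homological degree, $d$ and the pairing. The images of $G_{n'}\to G_n$ stabilize, for large $n'$, to a subgroup $G_n'$. The maps $G'_{n+1}\to G'_n$ are surjective. Since the characteristic is zero and $\fd=\varprojlim\operatorname{Lie}G_n$, Lemma \ref{lem.lagrangian} gives $\operatorname{Lie}G'_1=\fa^0$.

Choose maximal tori $T_n\subset G_n'$ with $T_{n+1}$ mapping onto $T_n$. The kernel of $G_n\to G_2$ is unipotent, so these maps are isomorphisms for $n\ge2$. Their limit is a torus $\T$ acting on $(P,F)$. By complete reducibility, there are coordinates on $P$ and bases of $F$ made of weight vectors.

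We claim that $\dim T_1\ge r$. The centralizer $\mathfrak z$ of $T_1$ in $\s^0(V)$ is reductive of rank $2r$. As $\fa^0$ is Lagrangian and $T_1$-stable, $\fa^0\cap\mathfrak z$ is Lagrangian in $\mathfrak z$. It is also the Lie algebra of a Cartan subgroup $T_1\times U$ of $G'_1$, with $U$ unipotent. A unipotent subgroup of the centralizer has dimension at most $(\dim\mathfrak z-2r)/2$. Hence
\[
\dim T_1=\tfrac12\dim\mathfrak z-\dim U\ge r.
\]

A rational cocharacter of $T_1$ has weights $\mp m$ on $V_0,V_4$, weights $\mp\lambda_i$ on $V_1,V_3$, and weights $\pm b_1,\dots,\pm b_{r-1}$ on $V_2$. In these coordinates the supertrace form is
\[
2\Bigl(m^2+\sum b_a^2-\sum\lambda_i^2\Bigr).
\]
The rational cocharacters form an isotropic subspace of dimension at least $r$. It therefore projects isomorphically both onto the $(m,b)$-space and onto the $\lambda$-space. Choose $\eta$ with $b=0$ and $m>0$, and choose $u$ with all $\lambda$-coordinates equal to $1$. Lift them to $\T$, and rescale $\eta$ to make it integral. The three stated equations say that their span is isotropic.
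\end{proof}

\begin{proposition}\label{prop.cubic}
Let $\alpha$ run over the weights of the coordinates of $P$. Then
\[
\sum_\alpha\alpha(\eta)\,\alpha(u)^2=m\rho(\rho-1)(3-\rho).
\]
\end{proposition}

\begin{proof}
For a virtual representation $\sum n_\beta e^\beta$ of $\T$, put $p=\sum n_\beta\,\beta(\eta)\beta(u)^2$. We evaluate $p$ in two ways on
\[
\chi=\sum_j(-1)^j[W^j]=-\sum_i(-1)^i[\Tor_i(N(I),\K)].
\]

Replace $N(I)$ by its associated graded module for $\m$, and then by a monomial initial module. This changes neither $\chi$ nor the codimension. A monomial module is filtered by twists of coordinate rings of coordinate subspaces, here of codimension at least four. So $\chi$ is an integral combination of terms $e^\beta\prod(1-e^\alpha)$, each with at least four factors $1-e^\alpha$. Its cubic Taylor term vanishes, and thus $p(\chi)=0$.

On the other hand, $W^j=0$ for $j\ge2$, and $W^1=(\m/\m^2)^*$. By Lemma \ref{lem.lagrangian}, $\fa^j=\s^j(V)$ for $j\le-2$, and $[\fa^{-1}]=[\s^{-1}(V)]-[(\fa^1)^*]$. By \eqref{eq.les}, the kernels of $\iota$ on $W^j$ and on $W^{1-j}$ are dual, so they vanish unless $j\in\{0,1\}$. Adding up,
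\[
\chi=[\fa^0]+[\m/\m^2]-[(\m/\m^2)^*]-[\s^{-1}(V)]+[\s^{-2}(V)]-[\s^{-3}(V)].
\]
Each weight of $\s^0(V)$ vanishes on $\eta$ or on $u$, so $p(\fa^0)=0$. Furthermore
\begin{gather*}
\s^{-1}(V)=(V_1\otimes V_4)\oplus(V_2\otimes V_3),\\
\s^{-2}(V)=(V_2\otimes V_4)\oplus\Sym^2V_3,\qquad \s^{-3}(V)=V_3\otimes V_4,
\end{gather*}
where $\Sym^2V_3$ is the ordinary symmetric square. Proposition \ref{prop.torus} gives
\begin{align*}
p(\s^{-1}(V))/m&=(r-\rho)(\rho-1)^2+\rho(4r-2-2\rho^2),\\
p(\s^{-2}(V))/m&=(2r\rho^2+2r-4\rho^2)+4\rho(r+1),\\
p(\s^{-3}(V))/m&=(r+\rho)(\rho+1)^2.
\end{align*}
In the alternating sum the terms in $r$ cancel, and we obtain
\[
2\sum_\alpha\alpha(\eta)\alpha(u)^2=m(-2\rho^3+8\rho^2-6\rho).\qedhere
\]
\end{proof}

\begin{remark}
For the maximal ideal of $\K[[x_1,\dots,x_4]]$ one has $(m;\lambda)=(2;1^4)$, and both sides equal $4$. For the ideal generated by a variable and the five Pfaffians of a generic skew $5\times5$ matrix, $(m;\lambda)=(3;2,1^5)$, and both sides equal $56/9$.
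\end{remark}

\section{Double links and quadratic transformations}\label{sec.graded}

A \emph{graded power series ring} is a power series ring $S$ over $\K$ whose variables have integer degrees, of any sign. A series is homogeneous if all its monomials have the same degree. Submodules of graded free modules which are stable under $\K^*$ are closed under taking homogeneous components. So generators, resolutions, comparison maps and pairings can all be chosen homogeneous.

\begin{definition}
A Gorenstein ideal $I\subset S$ has \emph{type} $(m;\lambda_1,\dots,\lambda_r)$ if it is generated by homogeneous elements $f_i$ of degrees $m-\lambda_i$, the module $F_4$ is generated in degree $2m$, and
\[
m>0,\qquad\sum\lambda_i^2=m^2.
\]
It is \emph{pure} of this type if, in addition, the $f_i$ are minimal generators and $F_2$ is generated in degree $m$. We put
\[
\nu=3m-\sum\lambda_i.
\]
\end{definition}

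By Proposition \ref{prop.torus}, the ideal of a minimal versal pair is pure for the grading $\eta$. Put $\theta=m-\lambda_1-\lambda_2-\lambda_3$. The \emph{quadratic transform} of $(m;\lambda)$ is
\[
(m+\theta;\ \lambda_1+\theta,\lambda_2+\theta,\lambda_3+\theta,\lambda_4,\dots,\lambda_r).
\]
This operation preserves $\nu$ and the equation $\sum\lambda_i^2=m^2$. It also preserves the inequality $m>0$, since $\lambda_1+\lambda_2+\lambda_3\le\sqrt3\,m$.

\begin{lemma}\label{lem.double}
Let $I$ be a non-licci Gorenstein ideal of type $(m;\lambda)$, and suppose that $c=(f_1,\dots,f_4)$ is a regular sequence. Then $J=(c):I=(c,g)$, with $g$ homogeneous of degree $\deg f_4+\theta$. Moreover:
\begin{enumerate}
\item Let $J=(c',h)$, where $c'$ is a regular sequence and the five elements are homogeneous, with the same degrees as $(c,g)$ up to order. Then $I'=(c'):J$ is Gorenstein. Its type is $(m;\lambda)$ if $\deg h=\deg g$, and the quadratic transform if $\deg h=\deg f_4$.
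\item If $I$ is pure and $c'=(f_1,f_2,f_3,g)$ is a regular sequence, then $I'$ is pure. Its type is the quadratic transform, possibly with some entries equal to zero removed. This holds for any choice of $g$ as above.
\end{enumerate}
\end{lemma}

\begin{proof}
All links of $I$ are proper, since $I$ is not licci. Let $\sigma$ and $\sigma'$ be the sums of the degrees in $c$ and $c'$. The module $J/(c)\cong\Ext^4(S/I,S)(-\sigma)$ is cyclic, generated in degree $\sigma-2m=\deg f_4+\theta$.

(1) We have $\sigma'-\sigma=\deg g-\deg h$, which is $0$ or $\theta$. Both $I/(c)$ and $I'/(c')$ are shifts of $\Ext^4(S/J,S)$. So $I'$ is generated by $c'$ and by elements of degrees $\deg f_j+\sigma'-\sigma$, for $j\ge5$. The module $\Ext^4(S/I',S)\cong(J/(c'))(\sigma')$ is generated by $h$. So $I'$ is Gorenstein, with last shift $\sigma'-\deg h=2(m+\sigma'-\sigma)$.

(2) We omit the twists by $\sigma$ and $\sigma'$. By \eqref{eq.cone}, $S/J$ has a resolution $G$ with
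\[
G_1=K_1\oplus F_4^*,\quad G_2=K_2\oplus F_3^*,\quad G_3=F_2^*,\quad G_4=(F_1/K_1)^*.
\]
Complete the basis $e_1,\dots,e_4$ of $K_1$ to a basis of $G_1$ by an element $e_g$ mapping to $g$. By \eqref{eq.adjoint}, $F_3^*$ has a basis $y_1,\dots,y_r$ with $dy_i\in f_ie_g+K_1$. The cycle $dy_i-(f_ie_g-ge_i)$, for $i\le 3$, lies in $K_1$, and so it is a boundary from $K_2$.

Let $K'$ be the Koszul complex of $c'$. We can therefore choose $K'\to G$ to send $e_i\wedge e_j$ to itself, and $e_i\wedge e_g$ into $y_i+K_2$, for $i,j\le3$. This map is split injective in degrees $0$, $1$ and $2$. After cancellation, \eqref{eq.cone} gives a resolution of $S/I'$ with first term $K_1'\oplus G_4^*$ and second term $G_3^*$. The latter is generated in degree $m+\theta$. Passing to the minimal resolution can only remove generators of $I'$ of that degree.
\end{proof}

\begin{proposition}\label{prop.positive}
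Let $I$ be a non-licci Gorenstein ideal of type $(m;\lambda)$ in a graded power series ring $P$. Let $\p$ be generated by the variables of degree $\ge0$ if $\nu>0$, and by the variables of degree $>0$ if $\nu\le0$. Then $\ell(I_\p)=\infty$.
\end{proposition}

\begin{proof}
We construct an infinite chain of links. Order the generators by increasing degree. Adjoin power series variables $X_{ij}$, for $i\le4<j$, of degree $\deg f_i-\deg f_j\le0$. Replace $f_i$ by $f_i+\sum_{j>4}X_{ij}f_j$ for $i\le4$. These four elements form a regular sequence. Indeed, at a prime containing them but not $I$, some $f_j$ with $j>4$ is a unit, and their derivatives with respect to the $X_{ij}$ are independent.

Let $J=(f_1,\dots,f_4,g)$ be the link. Apply the same construction to these five generators. By Lemma \ref{lem.double}(1), the result is a Gorenstein ideal having a type with the same $\nu$. Now repeat.

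Let $I'\subset S$ be any ideal in this chain. It is generated by homogeneous elements whose degrees have the form $m'-\lambda'_i$, where $m'>0$, $\sum\lambda_i'^2=m'^2$ and $3m'-\sum\lambda_i'=\nu$. Such a degree is nonnegative. It can vanish only if $\lambda'=(m',0,\dots,0)$ up to order, and then $\nu=2m'>0$.

Let $\m$ be the maximal ideal of $P$. By Lemma \ref{lem.generic}(1), $IS$ is not licci at the prime $\m S$, so $I'\subset\m S$. Every monomial in a generator of $I'$ thus involves a variable of $P$. The new variables have degree $\le0$, so the monomial must involve a variable in $\p$. Hence $I'\subset\p S$, and $\ell(I'_{\p S})$ is never zero.

If $\ell(I_\p)$ were finite, then by Lemma \ref{lem.generic}(2) the number $\ell(I'_{\p S})$ would decrease at every step. This is impossible.
\end{proof}

\section{A lemma on spinors}\label{sec.spinors}

To perform double links without new variables, we need generators of low degree to form regular sequences. We will obtain this from explicit first order deformations. They are built from the spinor coordinates of \cite{Re,CLW}, whose construction we include.

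\begin{lemma}\label{lem.spinor}
Let $I\subset S$ be pure of type $(m;\lambda)$. There is a finite set of homogeneous maps $b\colon F_1\to S$ of degree $-\nu/2$ with $b(d_2F_2)\subset I$. They induce elements $\varphi_b\in N(I)$, and have the following properties for every prime $\q$.
\begin{enumerate}
\item If $I\not\subset\q$, then the maps $b$, together with $d_1$, span $F_1^*\otimes k(\q)$.
\item If $I_\q=\q S_\q$ and $z\in\q S_\q\setminus\q^2S_\q$, then $\varphi_b(z)\neq0$ in $k(\q)$ for some $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a change of basis of degree zero, $F_2=V_2\otimes S$ with constant pairing. Let $\Sp$ be the spinor module of $V_2$, placed in degree zero, with Clifford relation $vv'+v'v=\langle v,v'\rangle$. We use two facts from \cite[Chapter III]{Ch}. First, a maximal isotropic subspace $E$ annihilates a unique line of $\Sp$, and $E$ is the full annihilator of this line. Second, there is a quadratic map $\pi\colon\Sp\to\Lambda^{r-1}V_2$ which sends a generator of this line to a generator of $\det E$.

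Off $V(I)$, the image $E$ of $d_3$ is a maximal isotropic subbundle of $F_2$, by \eqref{eq.adjoint}. The submodule of $\Sp\otimes S$ annihilated by $E$ is reflexive of rank one, hence free. Let $a$ be a homogeneous generator; it vanishes nowhere off $V(I)$. On that open set, $\det E\cong\det F_3\otimes F_4^*$ is trivialized both by the chosen bases and by $\pi(a)$. The ratio of the two trivializations extends to a unit of $S$. So, if $x_1,\dots,x_r$ is the basis of $F_3$ dual to that of $F_1$, then up to a unit
\begin{equation}\label{eq.minors}
\bigwedge_{j\ne i}d_3x_j=f_i\,\pi(a).
\end{equation}
The entries of $d_3x_j$ have degree $\lambda_j$. Comparing degrees gives $2\deg a=\sum\lambda_j-m=2m-\nu$.

The map $v\mapsto v\cdot a$ on $F_2$ vanishes on $E$. As $\Ext^2(S/I,S)=0$, there is a homogeneous map $\mathbf b\colon F_1\to\Sp\otimes S$ of degree $-\nu/2$ with
\[
\mathbf b(d_2v)=v\cdot a.
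\]
We take the maps $b$ to be the coordinates of $\mathbf b$. For $x\in F_3$, the map $e\mapsto d_3x\cdot\mathbf b(e)-\langle x,e\rangle a$ vanishes on $d_2F_2$, by \eqref{eq.adjoint} and the Clifford relation. As $\Ext^1(S/I,S)=0$, there is a linear map $t\colon F_3\to\Sp\otimes S$ with
\begin{equation}\label{eq.t}
d_3x\cdot\mathbf b(e)-\langle x,e\rangle a=d_1(e)\,t(x).
\end{equation}
Taking $x=d_4(1)$ gives $a=t(d_4(1))$. So $a$ has entries in $I$, and $b(d_2F_2)\subset I$.

If $I\not\subset\q$, then over $k(\q)$ we have $v\cdot a=0$ exactly when $d_2v=0$. So $\mathbf b$ is injective on $\operatorname{im}d_2=\ker d_1$ over $k(\q)$. This proves (1).

For (2), localize at $\q$ and suppose that all $\varphi_b(z)$ vanish. Write $z=d_1(e)$, so that $\mathbf b(e)\equiv0$ modulo $\q$. The class of $e$ in $\operatorname{coker}d_2\otimes k(\q)=\q/\q^2$ is nonzero. Hence there is $x\in F_3$ with $\langle x,e\rangle=1$ and $d_3x\in\q F_2$. By \eqref{eq.t}, the entries of $a$ lie in $(z)+\q^2$. By \eqref{eq.minors}, the minors of size $r-1$ of $d_3$ lie in $(z)+\q^5$. But $d_3$ is the transpose of $d_2$, so these minors generate the first Fitting ideal of $\q$. The Koszul presentation shows that this ideal contains the cube of each of four regular parameters, a contradiction.
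\end{proof}

\section{Descent}\label{sec.descent}

Call a homogeneous ideal $I$ \emph{negatively rigid} if every homogeneous element of negative degree in $N(I)$ is induced by a derivation. The derivation can then be taken homogeneous of the same degree.

\begin{proposition}\label{prop.descent}
Let $P$ be a graded power series ring whose variables have degree $\ge0$. Let $I\subset P$ be a pure, negatively rigid Gorenstein ideal with $\nu>0$. Then $I$ is licci.
\end{proposition}

\begin{proof}
Suppose not, and take a counterexample with $m$ minimal. Order the generators so that $\lambda_1\ge\lambda_2\ge\cdots$. The $i$-th row of $d_2$ is nonzero and has entries of degree $\lambda_i$, so $\lambda_i\ge0$. Put $\fc=(f_1,f_2,f_3)$. Since the grading is nonnegative, every homogeneous element of $I$ of degree less than $\deg f_4$ lies in $\fc$.

\smallskip
\emph{Step 1: $\lambda_2>0$.} Otherwise $\lambda=(m,0,\dots,0)$. Let $P^0$ be the power series ring on the variables of degree zero. Then $f_1$ is a nonzero nonunit of $P^0$; let $\varpi$ be a prime factor. Let $\mathfrak n\supset I$ be the prime generated by $\varpi$ and the variables of positive degree. The module $I/(f_1)$ is presented by the last $r-1$ rows of $d_2$, whose entries lie in $P^0$. Since $P_{\mathfrak n}$ is flat over the discrete valuation ring $P^0_{(\varpi)}$, the module $(I/(f_1))_{\mathfrak n}$ has projective dimension at most one. So $(P/I)_{\mathfrak n}$ has projective dimension at most two. This is absurd, as $I$ has height four.

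\smallskip
\emph{Step 2: $\theta<0$.} This is Noether's inequality. We have
\[
m^2=\sum\lambda_i^2\le\lambda_1^2+\lambda_2^2+\lambda_3(3m-\nu-\lambda_1-\lambda_2).
\]
If $m\ge\lambda_1+\lambda_2+\lambda_3$, then also
\[
m(m-3\lambda_3)\ge(\lambda_1+\lambda_2+\lambda_3)(\lambda_1+\lambda_2-2\lambda_3).
\]
Together these give $2(\lambda_1\lambda_2-\lambda_3^2)+\nu\lambda_3\le0$. This forces $\lambda_3=\lambda_2=0$, against Step 1.

\smallskip
\emph{Step 3: if $j\in\{3,4\}$ and a prime $\q$ contains $f_1,\dots,f_j$ but not $I$, then these elements are part of a regular system of parameters of $P_\q$.} The elements $\varphi_b$ of Lemma \ref{lem.spinor} have negative degree, so they are induced by homogeneous derivations $\zeta_b$. Let $e_i\in F_1$ be the basis vector mapping to $f_i$. For $i\le 4$, the element $\zeta_b(f_i)-b(e_i)$ lies in $I$ and has degree less than $\deg f_4$. So it lies in $\fc\subset\q$. Since $d_1$ vanishes on $e_1,\dots,e_j$ modulo $\q$, Lemma \ref{lem.spinor}(1) shows that the matrix $(\zeta_b(f_i))_{b,\,i\le j}$ has rank $j$ over $k(\q)$. This proves the assertion.

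In particular, $c=(f_1,\dots,f_4)$ is a regular sequence. Let $J=(c):I=(c,g)$. By Step 2, $\deg g<\deg f_4$.

\smallskip
\emph{Step 4: let $\psi\in N(J)$ be homogeneous of negative degree, and let $\gamma_1,\dots,\gamma_4,\gamma_g\in P$ be homogeneous lifts, of the corresponding degrees, of its values on $f_1,\dots,f_4,g$. Then $\psi$ is induced by a derivation $\zeta$ such that}
\[
\zeta(f_i)\equiv\gamma_i,\qquad\zeta(g)\equiv\gamma_g\pmod\fc.
\]
The $\gamma_i$ define $\gamma\in N((c))$. Let $(\varphi,\gamma)$ correspond to $(\psi,\gamma)$ under Lemma \ref{lem.deflink}. By uniqueness, $\varphi$ is homogeneous of the same degree as $\psi$. So it is induced by a homogeneous derivation $\zeta$. The element $\zeta(f_i)-\gamma_i$ of $I$ has degree less than $\deg f_4$, and so lies in $\fc$. Thus $\zeta$ induces $\gamma$, and hence $\psi$. Finally, $\zeta(g)-\gamma_g$ lies in $J$ and has degree less than both $\deg g$ and $\deg f_4$. So it lies in $\fc$ too.

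\smallskip
\emph{Step 5: $(f_1,f_2,f_3,g)$ is a regular sequence.} Suppose that $g$ lies in a minimal prime $\q$ of $\fc$. By Step 3, $f_4\notin\q$ and $\fc P_\q=\q P_\q$. Write $g=\sum_{i\le3}h_if_i$ in $P_\q$.

Let $S=P[[X]]$, with $\deg X=\theta$. The sequence $c_X=(f_1,f_2,f_3,g+Xf_4)$ is regular in $S$, because $f_4$ is regular modulo $\fc$. By Lemma \ref{lem.double}(2), the ideal $I_X=(c_X):JS$ is pure, with the same $\nu$. Let $\q'=\q S+(X)$. At $\q'$ the ideal $JS$ is the unit ideal, so $I_X$ localizes to $(c_X)S_{\q'}=\q'S_{\q'}$. The element
\[
z=Xf_4=(g+Xf_4)-\sum_{i\le3}h_if_i
\]
is a regular parameter of $S_{\q'}$.

Let $\varphi'\in N(I_X)$ be homogeneous of negative degree. Choose homogeneous lifts $\gamma'_1,\dots,\gamma'_4$ of its values on $c_X$. Lemma \ref{lem.deflink} gives $\psi'\in N(JS)$, of the same degree, whose values on $c_X$ have the same lifts. Reduce modulo $X$ and apply Step 4. We obtain a derivation $\zeta$ of $P$ such that, modulo $\q'$, we have $\gamma'_i\equiv\zeta(f_i)$ for $i\le3$ and $\gamma'_4\equiv\zeta(g)$. So in $k(\q')$
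\[
\varphi'(z)=\zeta(g)-\sum_{i\le3}h_i\zeta(f_i)=\sum_{i\le3}\zeta(h_i)f_i=0.
\]
This contradicts Lemma \ref{lem.spinor}(2) for $I_X$.

\smallskip
\emph{Step 6.} Put $c'=(f_1,f_2,f_3,g)$ and $I'=(c'):J$. By Lemma \ref{lem.double}(2), $I'\subset P$ is pure, with the same $\nu$ and with $m$ replaced by $m+\theta<m$. It is not licci, since $I$ is not.

It is also negatively rigid. Indeed, given a homogeneous $\varphi'\in N(I')$ of negative degree, extend it to a homogeneous deformation $(\varphi',\gamma')$ of $(I',(c'))$. Let $(\psi,\gamma')$ be the linked deformation of $(J,(c'))$. By Step 4, a single derivation induces both $\psi$ and $\gamma'$. By Lemma \ref{lem.deflink} it induces $\varphi'$. So $I'$ contradicts the minimality of $m$.
\end{proof}

\section{Proof of the main theorem}\label{sec.main}

It remains to show that a non-licci point of the universal subscheme would lead to an ideal satisfying the hypotheses of Proposition \ref{prop.descent}.

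\begin{proposition}\label{prop.universal}
The ideal of $\mathcal Z\subset H\times\A^4$ is licci at every point of $\mathcal Z$.
\end{proposition}

\begin{proof}
Suppose that the non-licci locus $\Sigma\subset\mathcal Z$ is nonempty. It is closed by Lemma \ref{lem.generic}. Choose a closed point of $\Sigma$ at which the minimal number $s$ of generators of the normal module is as small as possible. By semicontinuity, the normal module needs at least $s$ generators at every point of $\Sigma$, closed or not.

Complete at the chosen point and remove variables as in Remark \ref{rm.minimal}. By Proposition \ref{prop.family} and Lemma \ref{lem.generic}(1), we get a minimal versal pair $(P,I)$ with $I$ not licci and $\dim P=s$. Moreover, $N(I)_\q$ needs at least $s$ generators at every prime $\q$ with $\ell(I_\q)=\infty$. Now $N(I)$ is the quotient of the free module $\Der_\K(P)$, of rank $s$, by the derivations preserving $I$. So all these derivations lie in $\q\Der_\K(P)$. Apply this to the vector fields of the torus $\T$ of Proposition \ref{prop.torus}. We find that such a prime $\q$ contains every coordinate of nonzero weight.

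Grade $P$ by $\eta$, so that $I$ is pure, and take for $\q$ the prime $\p$ of Proposition \ref{prop.positive}. It follows that $\alpha(\eta)\ge0$ for every weight $\alpha$ of a coordinate. It also follows that, if $\nu\le0$, then $\alpha(\eta)=0$ implies $\alpha=0$.

Suppose that $\nu\le0$. Then $\rho=3-\nu/m\ge3$, and Proposition \ref{prop.cubic} gives
\[
\sum_\alpha\alpha(\eta)\alpha(u)^2\le0.
\]
So $\alpha(u)=0$ for every $\alpha$. But $f_1$ is a nonzero element of $P$ of weight $\rho-1\ne0$ for $u$, which is impossible.

Hence $\nu>0$. The ideal of a versal pair is negatively rigid, so $I$ is licci by Proposition \ref{prop.descent}. This is a contradiction.
\end{proof}

\begin{theorem}\label{th.main}
Let $X$ be a smooth quasi-projective fourfold over $\K$, and let $Z\subset X$ be a finite Gorenstein subscheme of length $n$, with ideal sheaf $\mathcal I$. Then $\dim\Ext^1(\O_Z,\O_Z)\ge4n$, and the following are equivalent:
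\begin{enumerate}
\item $\dim\Ext^1(\O_Z,\O_Z)=4n$;
\item the map $\Sym^2\mathcal I\to\mathcal I^2$ is an isomorphism;
\item $Z$ is smoothable and $[Z]$ is a smooth point of $\Hilb^n(X)$;
\item $\mathcal I$ is licci at every point of $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
All four conditions depend only on the completed local rings at the points of $Z$, so we may take $X=\A^4$. The inequality and the equivalence of (1) and (2) follow from \eqref{eq.length}. Condition (3) implies (1), because the smoothable component has dimension $4n$. Condition (4) implies (3) by Corollary \ref{cor.easy} and Proposition \ref{prop.family}.

Assume (1), so that $[Z]\in H$. By Proposition \ref{prop.universal}, the ideal of $\mathcal Z$ is licci at the points over $[Z]$. By Lemma \ref{lem.generic}(1), so is its restriction to the fibre. This is (4).
\end{proof}

\section{Conclusions and further developments}\label{sec.concl}

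Passing to an Artinian reduction extends the main theorem to ideals of any dimension.

\begin{theorem}\label{th.conormal}
Let $I$ be a Gorenstein ideal of height four in a regular local ring $S$ containing $\Q$. Then $I$ is licci if and only if $I/I^2$ is Cohen--Macaulay and $\delta(I_\q)=0$ for every minimal prime $\q$ of $I$. The last condition holds whenever $I$ is generically a complete intersection.
\end{theorem}

\begin{proof}
Complete $S$ and extend the residue field to its algebraic closure. By flatness and Lemma \ref{lem.generic}(1), this affects none of the conditions. So we may assume that $S=\K[[x_1,\dots,x_4,t_1,\dots,t_e]]$, where $t$ is a system of parameters of $B=S/I$.

Let $\bar I$ be the image of $I$ in $S/(t)$, and let $n$ be its colength. Since $t$ is regular on $B$, we have $\bar I/\bar I^2=(I/I^2)\otimes S/(t)$. Writing $e(t;-)$ for multiplicity,
\[
\len\bar I/\bar I^2\ \ge\ e(t;I/I^2)\ \ge\ 4\,e(t;B)=4n.
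\]
The first inequality is an equality exactly when $I/I^2$ is Cohen--Macaulay. The second follows from \eqref{eq.length} at the minimal primes $\q$ and the associativity formula. It is an equality exactly when all $\delta(I_\q)$ vanish. By \eqref{eq.length} and Theorem \ref{th.main}, both are equalities if and only if $\bar I$ is licci. By Lemma \ref{lem.generic}(1), this holds if and only if $I$ is licci.
\end{proof}

In particular, the first Koszul homology module detects the licci property, and with it the depth of all the others.

\begin{corollary}
Let $I$ be as in Theorem \ref{th.conormal}, and generically a complete intersection. The following are equivalent:
\begin{enumerate}
\item $I$ is licci;
\item all Koszul homology modules of $I$ are Cohen--Macaulay;
\item the first Koszul homology module of $I$ is Cohen--Macaulay;
\item $I/I^2$ is Cohen--Macaulay.
\end{enumerate}
\end{corollary}

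\begin{proof}
The implication (1)$\Rightarrow$(2) is Huneke's theorem \cite{Hu}, and (2)$\Rightarrow$(3) is trivial. The implication (3)$\Rightarrow$(4) is the theorem of Vasconcelos \cite{Va} recalled in the Introduction. Finally, (4)$\Rightarrow$(1) is Theorem \ref{th.conormal}.
\end{proof}

\begin{remark}\label{rm.sharp}
Theorem \ref{th.main} does not extend to fivefolds. A general graded Gorenstein algebra with Hilbert function $(1,5,5,1)$ is a smooth point of the smoothable component of $\Hilb^{12}(\A^5)$ \cite{Je}. Its ideal has height $5$, initial degree $2$ and last shift $8\le(5-1)\cdot2$, so it is not licci by \cite[Corollary 5.13]{HU}. The Gorenstein hypothesis is needed already for the inequality: a general algebra with Hilbert function $(1,4,3)$ has a tangent space of dimension $25<32$ in $\Hilb^8(\A^4)$ \cite{IE}.
\end{remark}

Our argument uses the vanishing of $H^2(\s)$, and not merely that of the obstructions it contains. It therefore says nothing about smooth points on other components of the Gorenstein locus of a fourfold, except that their tangent spaces have dimension greater than $4n$. For a finite subscheme, $H^2(\s)$ carries a nondegenerate pairing. It would be interesting to know how much of the torus of Section \ref{sec.torus} survives when this space is small.

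\end{document}
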